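# Gradient blow-up for totally linearly degenerate systems of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Majda conjectured that a smooth solution of a totally linearly degenerate system of conservation laws cannot lose regularity while it stays in a compact subset of the state space. We give a counterexample in three space dimensions, with a strictly convex entropy and smooth, compactly supported data. The same phenomenon occurs for timelike minimal graphs over $\mathbb R^{1+4}$. The solutions concentrate a static soliton whose length scale is chosen in advance, and the blow-up can be arbitrarily fast.

## 1. Introduction

We consider systems of conservation laws
$$\partial_t\mathcal U+\sum_{j=1}^d\partial_j\mathcal F_j(\mathcal U)=0,\tag{1.1}$$
where $\mathcal U$ takes values in an open set $\mathcal D\subset\mathbb R^m$. An entropy with positive definite Hessian on $\mathcal D$ symmetrizes (1.1). By the continuation principle of [M, Chapter 2], an $H^s$ solution, $s>\frac d2+1$, can then break down at a finite time only if

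(i) $\mathcal U$ leaves every compact subset of $\mathcal D$, or

(ii) $\|\nabla_{t,x}\mathcal U\|_{L^\infty}$ becomes unbounded.

The system is *totally linearly degenerate* if, for each $\omega\in\mathbb S^{d-1}$, every eigenvalue of $\sum_j\omega_jD\mathcal F_j(\mathcal U)$ has zero derivative along its own eigenvectors. This removes the steepening of waves which produces shocks. Majda conjectured [M, p. 89] (see also [HY]) that such systems typically have global smooth solutions unless (i) occurs, and that (ii) never occurs without (i), for any smooth data. We disprove the last assertion.

Let $V$ be the space of symmetric, trace-free $3\times3$ matrices. Our first system, for $\mathcal U=(v,F)\in V\times(V\otimes\mathbb R^3)$ and $d=3$, has the form
$$\partial_tv=\operatorname{div}DW(F),\qquad\partial_tF=\nabla v.\tag{1.2}$$
Our second system describes timelike minimal graphs $u:\mathbb R^{1+4}\to\mathbb R^3$:
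$$\partial_\mu\big(\sqrt{-\det\mathbf g}\;\mathbf g^{\mu\nu}\partial_\nu u\big)=0,\qquad\mathbf g_{\mu\nu}=\mathbf m_{\mu\nu}+\partial_\mu u\cdot\partial_\nu u,\tag{1.3}$$
where $\mathbf m$ is the Minkowski metric. To each system we associate a quadratic polynomial $P$. For (1.2), $P(x)=x\otimes x-\frac13|x|^2I$. For (1.3), $P$ is the Hopf map $P(z_1,z_2)=(2z_1\bar z_2,|z_1|^2-|z_2|^2)$ on $\mathbb R^4=\mathbb C^2$.

The set $\Lambda$ of admissible length scales consists of the positive $\lambda\in C^\infty([-1,0))$ such that $\lambda(t)\to0$ as $t\to0$, and
$$|\partial_t^k\log\lambda(t)|\le C_{k,\epsilon}\,\lambda(t)^{-\epsilon}\qquad\text{for all }k\ge1,\ \epsilon>0.\tag{1.4}$$

**Theorem 1.1.** *There exist a quartic polynomial $W$ and an open set $\mathcal D\ni0$, star-shaped about $0$, with the following properties. The system (1.2) is totally linearly degenerate on $\mathcal D$, and its entropy $\frac12|v|^2+W(F)$ has positive definite Hessian there.*

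*For each $\lambda\in\Lambda$, there exist $\tau>0$ and $u\in C^\infty([-\tau,0)\times\mathbb R^3;V)$, supported in a fixed ball, such that $\mathcal U=(\partial_tu,\nabla u)$ solves (1.2), takes values in a compact subset of $\mathcal D$, and satisfies*
$$\nabla^2u(t,0)=\lambda(t)^{-1}\nabla^2P,\qquad-\tau\le t<0.\tag{1.5}$$

**Theorem 1.2.** *For each $\lambda\in\Lambda$, there exist $\tau>0$ and a solution $u\in C^\infty([-\tau,0)\times\mathbb R^4;\mathbb R^3)$ of (1.3), supported in a fixed ball, such that $\nabla u$ is bounded, $|\partial_tu|\le\frac12$, and (1.5) holds. In particular, the graph remains uniformly timelike.*

*Remark 1.* In both cases, $u$ extends smoothly to $t=0$ away from $x=0$. Near $x=0$, and uniformly in $t$,
$$u(t,x)=\lambda(t)\,Q\Big(\frac{|x|}{\lambda(t)}\Big)P\Big(\frac x{|x|}\Big)+u_e(t,x),\qquad|\nabla_{t,x}u_e|\le C|x|^{3/2}.\tag{1.6}$$
Here $Q(|x|)P(x/|x|)$ is a static solution, and $Q(\rho)/\rho\to a>0$ as $\rho\to\infty$. Thus $\nabla u$ develops a bounded discontinuity at a single point.

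*Remark 2.* The set $\Lambda$ contains $e^{-1/|t|}$ and the oscillating scale $\exp(-|t|^{-1}(2+\sin\frac1t))$. It also contains arbitrarily fast rates. Given $L_j\ge1$, let
$$\theta(x)=\sum_{j\ge1}2^{-j}(1+x/L_j)^{-1},\qquad\lambda(t)=\exp(-\theta^{-1}(-t)).$$
Since $-\theta'\ge c(1+x)^{-2}$ and $|\theta^{(k)}|\le k!$ for $x\ge0$, each derivative of $\log\lambda$ is bounded by a power of $1+|\log\lambda|$. So $\lambda\in\Lambda$. Moreover, $\lambda(t)<e^{-L_j}$ when $|t|<2^{-j-1}$.

*Remark 3.* The system (1.3) is equivalent to $\mathbf g^{\mu\nu}\partial_\mu\partial_\nu u=0$, and is a standard example of total linear degeneracy. Indeed, varying $\partial u$ in the direction $b\otimes\zeta$ changes $\mathbf g^{\mu\nu}\zeta_\mu\zeta_\nu$, to first order, by a multiple of itself. Its characteristics have constant multiplicity, while the nonzero speeds of (1.2) may cross.

*Remark 4.* Our data are large and specially prepared. We make no claim about generic data, small data, the Chaplygin gas, or $d\le2$.

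*Remark 5.* The strategy comes from the work of Pillai [P] on critical wave maps. There, the exact length scale of the soliton is selected first. The radiation is an unknown, determined by matching the solution near the soliton to a wave far from it. We keep this order of construction, but match differently. The scale $\lambda(t)$ is imposed as a datum at $r=0$, and the equation is solved outwards in $r$. A weighted estimate across $r\sim\lambda(t)$ replaces the term-by-term matching of [P], and no spectral theory is needed.

We now describe related work. In one dimension, the conjecture holds for strictly hyperbolic systems with a full set of Riemann invariants [RS]; see [LPYZ] for further cases. In higher dimensions, small data results are known for timelike minimal surfaces [B, L, AAI], and for symmetric flows of Chaplygin gases [G, HY]. To our knowledge, no counterexample was previously known.

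The closest result to Theorem 1.2 is that of Bahouri, Marachli and Perelman [BMP]. They extended the method of Krieger, Schlag and Tataru [KST] to timelike minimal hypersurfaces of $\mathbb R^{1+8}$ which collapse onto the Simons cone. Their solutions have polynomial rates, are constructed in finite regularity, and are not Lipschitz graphs over a hyperplane. For smooth singularity formation in the energy critical wave equation, see [K].

The cone in Theorem 1.2 is that of Lawson and Osserman [LO], and the corresponding soliton is due to Ding and Yuan [DY]. The cone in Theorem 1.1 is the map which Šverák and Yan [SY] showed to minimize a strongly convex functional, using a quadratic null Lagrangian. We borrow that device. Our new requirement is that $W$ be quadratic in rank-one directions. Stored energies whose plane waves obey linear equations go back to the Hadamard materials of [J]. Exchanging time and space is classical in control theory [C], and our limit at $r=0$ follows the Fuchsian method, as in [R].

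## 2. Notation

We write $r=|x|$, $n=x/r$ and $s=\log r$. The adjugate of a $3\times3$ matrix $M$ is $\operatorname{adj}M$, and $\Omega(\xi)$ is the matrix of $\eta\mapsto\xi\times\eta$.

An element $F\in V\otimes\mathbb R^3$ has components $F_{ijk}$, symmetric and trace-free in $i,j$, with $(\nabla u)_{ijk}=\partial_ku_{ij}$. Rotations act on all three indices. For $\xi\in\mathbb R^3$, we let $F[\xi]$ be the matrix with entries $F[\xi]_{ik}=\sum_jF_{ijk}\xi_j$. Tensors carry the Euclidean norm, and cubic forms in $\xi$ carry the norm of $L^2(\mathbb S^2)$.

We extend $\lambda$ to a smooth positive function on $(-\infty,0)$ which is constant for $t\le-2$. We set
$$\sigma=s-\log\lambda(t)\quad(t<0),\qquad\sigma=+\infty\quad(t\ge0).$$
A function of $(t,r)$ is $O(r^{\mu-})$ if, for all $k\ge0$ and $\epsilon>0$, its $k$th derivative in $t$ is bounded by $C_{k,\epsilon}r^{\mu-\epsilon}$, uniformly in $t$. Sobolev norms are taken in $t\in\mathbb R$, at fixed $r$.

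## 3. Summary of the Proof

We take $W$ to be a sum of squares of null Lagrangians, plus one more null Lagrangian. This makes every plane wave obey a linear equation, which gives linear degeneracy. One square is chosen so that a nonlinear cone $a|x|P(n)$ solves the static equation. Two others vanish on equivariant maps, and serve only to make $W$ convex near the relevant states.

For $u=f(t,r)P(n)$, both systems reduce to a scalar wave equation for $f$. Its static solutions are orbits of a planar flow in $s$. The soliton is an orbit from the saddle $f=0$ to the cone $f=ar$, which is a sink.

We then use $s$ as the evolution variable. The modulated soliton $\lambda Q(r/\lambda)$ has error $O(r^{2-})$. Perturbations grow no faster than $r^{5/4}$, both for $r\ll\lambda$ and for $r\gg\lambda$. The transition between these regions has bounded length in $s$, and costs only a constant. Since $\frac54<2$, we obtain an exact solution for all $t\in\mathbb R$ and small $r>0$. Its deviation from the cone in the outer region is the radiation which $\lambda$ requires.

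Finally, we prove smoothness at $r=0$ for $t<0$, and truncate using finite speed of propagation.

## 4. Construction of the Ansatz

### 4.1. The stored energy function

If $u=f(r)P(n)$ in $\mathbb R^3$, $q=f/r$ and $p=f'$, then $\nabla u$ equals
$$F(q,p,n):=(p+3q)G_1(n)+(p-2q)G_3(n),\tag{4.1}$$
where
$$G_1(n)_{ijk}=\tfrac15\big(\delta_{ik}n_j+\delta_{jk}n_i-\tfrac23\delta_{ij}n_k\big),\qquad G_3(n)_{ijk}=n_in_jn_k-\tfrac15\big(\delta_{ij}n_k+\delta_{ik}n_j+\delta_{jk}n_i\big).$$
The components of $G_l$ are spherical harmonics of degree $l$. Let $V_l$ be the span of the tensors $G_l(n)$, $n\in\mathbb S^2$. Then $V_1$ and $V_3$ are irreducible representations of $SO(3)$, of dimensions $3$ and $7$, and $V_3$ consists of the fully symmetric trace-free tensors. Let $\Pi$ be the orthogonal projection onto $(V_1\oplus V_3)^\perp$.

For $F\in V\otimes\mathbb R^3$, define a matrix $K$, a scalar $N$, a symmetric matrix $X$ and a cubic form $\Psi$ by
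$$K(F)=\sum_{j=1}^3\operatorname{adj}F[e_j],\qquad N(F)=\operatorname{tr}K(F),$$
$$\xi\cdot X(F)\xi=\tfrac12\big(\operatorname{tr}\operatorname{adj}F[\xi]-\xi\cdot K(F)\xi\big),\qquad\Psi(F)(\xi)=\operatorname{tr}\big(\Omega(\xi)\operatorname{adj}F[\xi]\big).$$
For a constant $\kappa>0$ to be chosen, we set
$$W_0=\tfrac12|F|^2+\tfrac12|X|^2-\tfrac7{12}N,\qquad W=W_0+\kappa\big(|\Pi F|^2+|\Psi|^2\big).\tag{4.2}$$
Both functions are invariant under $SO(3)$.

**Lemma 4.1.** *At $F=F(q,p,n)$, we have $\Pi F=0$, $\Psi(F)=0$, and $W=W_0=\frac13e(q,p)$, where*
$$e(q,p)=(1+q^2)p^2+6q^2-\tfrac74(2pq+q^2).$$
*If $T\in V_3$ and $\Theta(\xi)=\sum T_{ijk}\xi_i\xi_j\xi_k$, then*
$$\big(D\Psi(F)T\big)(\xi)=-\tfrac19(p+3q)\,(n\times\xi)\cdot\nabla\Theta(\xi).\tag{4.3}$$

*Proof.* Take $n=e_3$ and $\xi=(\xi',\xi_3)$. Then
$$F[\xi]=\begin{pmatrix}q\xi_3I&-\frac p3\xi'\\ q\xi'^T&\frac{2p}3\xi_3\end{pmatrix},\qquad
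\operatorname{adj}F[\xi]=\begin{pmatrix}\frac{pq}3\big((2\xi_3^2+|\xi'|^2)I-\xi'\xi'^T\big)&\frac{pq}3\xi_3\xi'\\-q^2\xi_3\xi'^T&q^2\xi_3^2\end{pmatrix}.$$
Hence $K=\operatorname{diag}(pq,pq,q^2)$, $N=2pq+q^2$, and $X=pq\,P(n)$. Also $|P(n)|^2=\frac23$ and $|F|^2=\frac23(p^2+6q^2)$. This gives the value of $W_0$, and $\Pi F=0$ by (4.1).

Next, let $M=S+\Omega(\nu)$, with $S$ symmetric. We have
$$\operatorname{adj}M=M^2-(\operatorname{tr}M)M+(\operatorname{tr}\operatorname{adj}M)I,\qquad S\Omega(\nu)+\Omega(\nu)S=\Omega\big((\operatorname{tr}S)\nu-S\nu\big).$$
So the antisymmetric part of $\operatorname{adj}M$ is $-\Omega(S\nu)$, and $\operatorname{tr}(\Omega(\xi)\operatorname{adj}M)=2\nu\cdot S\xi$.

For $M=F[\xi]$, we have $\nu=-\frac16(p+3q)\,n\times\xi$, while $S\xi$ lies in the span of $n$ and $\xi$. Thus $\Psi(F)=0$. Adding $T$ to $F$ leaves $\nu$ unchanged, and adds $T[\xi]\xi=\frac13\nabla\Theta$ to $S\xi$. This proves (4.3). ∎

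**Lemma 4.2.** *For every $\kappa>0$, the system (1.2) is totally linearly degenerate.*

*Proof.* Fix a unit vector $\omega$. For $b\in V$, we have $(b\otimes\omega)[\xi]=(b\xi)\otimes\omega$, and $\operatorname{adj}(M+\eta\otimes\omega)$ is affine in $\eta$. Therefore $X$, $N$ and $\Psi$ are affine on each affine space $F+V\otimes\omega$, and $W$ is a quadratic polynomial there. Consequently, the symmetric operator on $V$ defined by
$$\langle\mathcal C(F,\omega)b,b\rangle=D^2W(F)[b\otimes\omega,b\otimes\omega]$$
satisfies
$$\mathcal C(F,\omega)\ge I,\qquad\mathcal C(F+b\otimes\omega,\omega)=\mathcal C(F,\omega).\tag{4.4}$$

The symbol of (1.2) is $(\dot v,\dot F)\mapsto-\big((D^2W(F)\dot F)\omega,\ \dot v\otimes\omega\big)$. Its range lies in $V\times(V\otimes\omega)$. Its eigenvalues are $0$, with multiplicity ten, and $\pm\sqrt c$, where $c$ runs over the eigenvalues of $\mathcal C(F,\omega)$.

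The zero eigenvalue is constant. An eigenvector for a nonzero eigenvalue has $\dot F\in V\otimes\omega$. By (4.4), all eigenvalues are constant along the line through $(v,F)$ in that direction. ∎

Let
$$\Delta=\{(q,p):q\le p\le\min(3q,2)\},\qquad\mathcal K=\{F(q,p,n):(q,p)\in\Delta,\ n\in\mathbb S^2\}.$$
The set $\Delta$ is the triangle with vertices $(0,0)$, $(\frac23,2)$ and $(2,2)$.

**Lemma 4.3.** *If $\kappa$ is sufficiently large, then $D^2W$ is positive definite at every point of $\mathcal K$.*

*Proof.* Since $\Psi$ vanishes on $\mathcal K$, for $F\in\mathcal K$ we have
$$D^2W(F)[\dot F,\dot F]=D^2W_0(F)[\dot F,\dot F]+2\kappa\big(|\Pi\dot F|^2+|D\Psi(F)\dot F|^2\big).$$
The set of pairs $(F,\dot F)$ with $F\in\mathcal K$ and $|\dot F|=1$ is compact. So it suffices to show that $D^2W_0(F)$ is positive definite on
$$Z_F=(V_1\oplus V_3)\cap\ker D\Psi(F).$$

*Step 1: the function $e$.* We have $e_{pp}>0$ and
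$$\tfrac14\det D^2e=\tfrac{19}{16}+p^2+\tfrac{17}4q^2+7pq-3p^2q^2.$$
On $[0,2]^2$, each of $p^2$, $q^2$ and $pq$ is at least $\frac14p^2q^2$. Since $\frac14(1+\frac{17}4+7)>3$, the Hessian $D^2e$ is positive definite there. Thus $D^2W_0(F(q,p,n))$ is positive definite on the span of $G_1(n)$ and $G_3(n)$.

*Step 2: $F=0$.* Here $Z_0=V_1\oplus V_3$, and $D^2W_0(0)$ is invariant under rotations. By Schur's lemma, the two summands are orthogonal for this form, and it is a multiple of the norm on each. Step 1 shows that both multiples are positive.

*Step 3: $F=F(q,p,n)\ne0$.* Now $p+3q>0$. Let $\partial_1F,\partial_2F$ be the derivatives of (4.1) in $n$ along an orthonormal tangent frame. We claim that
$$Z_F=\operatorname{span}\{G_1(n),G_3(n)\}\oplus\operatorname{span}\{\partial_1F,\partial_2F\}.\tag{4.5}$$
The right-hand side lies in $Z_F$, because $\Psi$ vanishes on all the tensors (4.1). Its projection to $V_1$ is surjective, since $p+3q\ne0$. So it remains to consider $T\in Z_F\cap V_3$. By (4.3), the harmonic cubic $\Theta$ is invariant under rotations about $n$. Hence $T$ is a multiple of $G_3(n)$, which proves (4.5).

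Rotations about $n$ preserve $D^2W_0(F)$, fix the first summand in (4.5), and rotate the second. So the summands are orthogonal for $D^2W_0(F)$, and it suffices to show that its trace on the second is positive. The function $n\mapsto W_0(F(q,p,n))$ is constant. Applying the spherical Laplacian to it gives
$$\begin{aligned}\sum_{i=1}^2D^2W_0[\partial_iF,\partial_iF]&=DW_0(F)\big[2(p+3q)G_1+12(p-2q)G_3\big]\\&=\tfrac13\big((8p-12q)e_p+(6q-2p)e_q\big)\\&=\tfrac13\big(23p^2-90pq+93q^2+4pq(p-q)(6q-p)\big).\end{aligned}$$
The quadratic part is positive definite, since $90^2<4\cdot23\cdot93$. The quartic part is nonnegative on $\Delta$. ∎

We fix such a $\kappa$, and choose $\delta>0$ so that $D^2W$ is positive definite on the $\delta$-neighborhood of $\mathcal K$. Let
$$\mathcal D=V\times\{F:\operatorname{dist}(F,\mathcal K)<\delta\}.$$
This set is star-shaped about $0$, because $\mathcal K$ is. Smooth solutions of (1.2) satisfy
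$$\partial_t\big(\tfrac12|v|^2+W(F)\big)=\operatorname{div}\big(v\cdot DW(F)\big).$$
This proves the assertions of Theorem 1.1 which concern the system itself.

### 4.2. The equivariant reduction

Let $u=f(t,r)P(n)$, and write
$$U=(q,p,y)=(f/r,\ \partial_rf,\ \partial_tf).$$
The equation $\partial_t^2u=\operatorname{div}DW(\nabla u)$ and the equation (1.3) come from actions invariant under $SO(3)$ and $U(2)$, respectively. In both cases, the stabilizer of $n$ fixes only the multiples of $P(n)$ in the target. The Euler–Lagrange expression of $u$ is therefore a multiple of $P(n)$, and it can be computed by varying $f$.

Up to constants, the reduced Lagrangians are
$$r^2\big(y^2-e(q,p)\big)\qquad\text{and}\qquad r(r^2+4f^2)\sqrt{1+p^2-y^2}.$$
The second formula holds because the differential of the Hopf map $\mathbb S^3\to\mathbb S^2$ has singular values $2,2,0$. In the first, the term $r^2(2pq+q^2)=\partial_r(rf^2)$ does not affect the equation.

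In both cases, we obtain
$$\partial_r^2f=\alpha(U)\,\partial_t^2f+\beta(U)\,\partial_t\partial_rf+\frac{g(U)}r.\tag{4.6}$$
For (1.2),
$$\alpha=\frac1{1+q^2},\qquad\beta=0,\qquad g=\frac{6q-2p-qp^2}{1+q^2}.$$
For (1.3),
$$\alpha=\frac{1+p^2}{1-y^2},\qquad\beta=\frac{-2py}{1-y^2},\qquad g=\frac{(1+p^2-y^2)\big(8q-(3+4q^2)p\big)}{(1-y^2)(1+4q^2)}.$$

We work where $|y|<1$, so that $\alpha>0$. The functions $\alpha$ and $g$ are even in $y$, and $\beta$ is odd in $y$. Under $(q,p)\mapsto(-q,-p)$, $\alpha$ is even, while $\beta$ and $g$ are odd.

With $s$ as the evolution variable, (4.6) becomes
$$\partial_sU=rM(U)\partial_tU+\Phi(U),\qquad M=\begin{pmatrix}0&0&0\\0&\beta&\alpha\\0&1&0\end{pmatrix},\qquad\Phi=\begin{pmatrix}p-q\\g\\0\end{pmatrix}.\tag{4.7}$$
If $H(U)=\operatorname{diag}(4,1,\alpha(U))$, then $HM$ is symmetric.

### 4.3. The soliton

Static solutions satisfy
$$q'=p-q,\qquad p'=g(q,p,0).\tag{4.8}$$
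The equilibria in the first quadrant are $(0,0)$ and $(a,a)$, with the following data.

| System | $a$ | $(g_q,g_p)$ at $(0,0)$ | Eigenvalues | $(g_q,g_p)$ at $(a,a)$ | Eigenvalues |
|---|---|---|---|---|---|
| (1.2) | $2$ | $(6,-2)$ | $1,\ -4$ | $(\frac25,-2)$ | $\frac12\big(-3\pm\sqrt{13/5}\big)$ |
| (1.3) | $\frac{\sqrt5}2$ | $(8,-3)$ | $1,\ -5$ | $(-\frac34,-3)$ | $-\frac32,\ -\frac52$ |

In both cases, the unstable direction at the origin is $(1,2)$, and both eigenvalues at $(a,a)$ are less than $-\frac12$.

**Lemma 4.4.** *There is a solution $(q^0,p^0)(\sigma)$ of (4.8), $\sigma\in\mathbb R$, which tends to $(a,a)$ as $\sigma\to\infty$. Near $\sigma=-\infty$, it is a smooth function of $e^\sigma$, equal to $e^\sigma(1,2)+O(e^{2\sigma})$. Each of its derivatives of positive order is $O(e^{-|\sigma|/2})$. For (1.2), it lies in $\Delta$.*

*Proof.* Take the branch of the unstable manifold of the origin which enters the first quadrant, and normalize it by a translation in $\sigma$. Once convergence to $(a,a)$ is known, the bounds follow from the table and (4.8).

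For (1.2), the orbit starts in $\Delta$. On the three sides of $\Delta$, we have
$$(p-q)'=\frac{q(4-q^2)}{1+q^2}\ge0\quad\text{if }p=q,$$
$$(p-3q)'=-\frac{9q^3}{1+q^2}-6q\le0\quad\text{if }p=3q,\qquad p'=\frac{2q-4}{1+q^2}\le0\quad\text{if }p=2.$$
So $\Delta$ is forward invariant, and $q$ is nondecreasing along the orbit. Hence $q$ is a positive constant on the $\omega$-limit set. That set is invariant, and so it is $\{(2,2)\}$.

For (1.3), the square $[0,2]^2$ is forward invariant, since $8q<2(3+4q^2)$. The vector field divided by $1+p^2$ has negative divergence, so there are no periodic orbits. The stable direction at the origin is $(1,-4)$, so the local stable manifold meets the square only at the origin. Therefore the origin is not in the $\omega$-limit set. By the Poincaré–Bendixson theorem, that set contains the sink $(a,a)$, and the orbit converges to it. ∎

### 4.4. The modulated soliton

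Let $Q(\rho)=\rho\,q^0(\log\rho)$. Our ansatz is $f^0=rq^0(\sigma)$. It equals $\lambda Q(r/\lambda)$ for $t<0$, and $ar$ for $t\ge0$. Its state is
$$U^0=\big(q^0(\sigma),\ p^0(\sigma),\ y^0\big),\qquad y^0=r\,\partial_t\big(q^0(\sigma)\big).$$

**Lemma 4.5.** *Suppose $|\varphi^{(j)}(\sigma)|\le C_je^{-|\sigma|/2}$ for all $j\ge1$. Then $\varphi(\sigma)$ is a smooth function of $(t,r)\in\mathbb R\times(0,1]$, and it is $O(r^{0-})$. Moreover, $y^0=O(r^{1-})$, and the error*
$$\mathrm{Err}=rM(U^0)\partial_tU^0+\Phi(U^0)-\partial_sU^0$$
*is $O(r^{2-})$ and is supported in $-2\le t\le0$.*

*Proof.* Let $t<0$, $k\ge1$, $i\ge0$ and $0<\epsilon<\frac12$. The chain rule and (1.4) give
$$|\partial_s^i\partial_t^k\varphi(\sigma)|\le C\lambda^{-\epsilon}e^{-|\sigma|/2}=Cr^{-\epsilon}e^{\epsilon\sigma-|\sigma|/2}.$$
This is at most $Cr^{-\epsilon}$, and it tends to zero as $t\to0^-$, locally uniformly in $r>0$. The pure $s$ derivatives also tend to zero. This proves the claims about $\varphi$, and hence the bound on $y^0$.

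The first and third components of $\mathrm{Err}$ vanish. The second is
$$r\alpha(U^0)\partial_ty^0+r\beta(U^0)\partial_tp^0+g(q^0,p^0,y^0)-g(q^0,p^0,0).$$
Each of the first two terms, and the difference of the last two, is $O(r^{2-})$, because $\beta$ is odd and $g$ is even in $y$. All of them vanish for $t\notin[-2,0]$. ∎

## 5. Constructing the exact solution

### 5.1. Evolution in the radial variable

**Proposition 5.1.** *There exist $r_0>0$ and a smooth solution $f$ of (4.6) on $\mathbb R\times(0,r_0]$ whose state satisfies $U-U^0=O(r^{2-})$.*

*Proof.* **The weight.** Let $B(\sigma)$ and $H^0(\sigma)$ be the values of $D\Phi$ and $H$ at $(q^0(\sigma),p^0(\sigma),0)$. Define
$$\gamma(\sigma)=\max\Big\{\langle H^0Bz,z\rangle+\tfrac12\langle\partial_\sigma H^0z,z\rangle:\ \langle H^0z,z\rangle=1\Big\}.$$
Since $g_y=0$ at $y=0$, the limits of $\gamma$ at $\pm\infty$ equal
$$\max\Big\{0,\ \frac{g_p-1}2+\sqrt{\frac{(g_p+1)^2}4+\frac{(4+g_q)^2}{16}}\Big\},$$
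evaluated at the corresponding equilibria. By the table, they are $\sqrt{13/2}-\frac32$ and $0$ for (1.2), and $\sqrt{10}-2$ and $0$ for (1.3). All are less than $\frac54$. We can therefore choose $h$ with
$$h'\in C_c^\infty(\mathbb R),\qquad\gamma\le\tfrac54+h'.\tag{5.1}$$
The function $h$ is bounded, and Lemma 4.5 applies to it.

**The equation for the correction.** Writing $U=U^0+w$ in (4.7), we get
$$\partial_sw=rM(U)\partial_tw+\mathcal G(t,r,w)+\mathrm{Err},\tag{5.2}$$
where
$$\mathcal G=\Phi(U^0+w)-\Phi(U^0)+r\big(M(U^0+w)-M(U^0)\big)\partial_tU^0.$$
For $r$ and $w$ small, Lemma 4.5 gives
$$\mathcal G(t,r,0)=0,\qquad|D_w\mathcal G-B(\sigma)|\le C(|w|+r^{1/2}),\qquad|\partial_t^jD_w^i\mathcal G|\le C_{i,j,\epsilon}r^{-\epsilon}.\tag{5.3}$$

Let $0<r_*<r_0$, and solve (5.2) for $r\ge r_*$, with $w=0$ at $r=r_*$. This is a symmetric hyperbolic system in one variable. Its solution belongs to every $H^k$, and continues as long as it is small in $W^{1,\infty}$ [M, Chapter 2]. We work on an interval of $r$ on which
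$$\|w\|_{H^3}\le r.\tag{5.4}$$
All constants below are independent of $r_*$, and of $r_0$ when it is small.

**Commutation.** We prove by induction on $k$ that, for every $\epsilon>0$,
$$\|\partial_t^kw\|_{L^2}\le C_{k,\epsilon}r^{2-\epsilon}.\tag{5.5}$$
The function $z=\partial_t^kw$ satisfies
$$\partial_sz=rM(U)\partial_tz+B(\sigma)z+R_k+\partial_t^k\mathrm{Err}.$$
We claim that
$$\|R_k\|_{L^2}\le C_kr^{1/2}\|z\|_{L^2}+C_{k,\epsilon}r^{-\epsilon}\sum_{j<k}\|\partial_t^jw\|_{L^2}.\tag{5.6}$$

For $k=0$, this follows from (5.3) and (5.4). For $k\ge1$, $R_k$ is the sum of $(D_w\mathcal G-B)z$ and of terms
$$b\cdot\partial_t^{k_1}w\cdots\partial_t^{k_i}w,\qquad i\ge1,\quad k_j\le k,\quad k_1+\dots+k_i\le k+1,\quad|b|\le C_\epsilon r^{-\epsilon}.$$
A term with a factor of order $k$ can only come from the commutator with $rM(U)\partial_t$. In that case $|b|\le Cr^{1/2}$, and the other factors have order at most one, so they are bounded by (5.4).

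In every other term, we put a factor of highest order in $L^2$. The remaining factors have integer order at most $(k+1)/2$, hence at most $\max(2,k-2)$. They are bounded in $L^\infty$ by (5.4) and the induction hypothesis. This proves (5.6).

**The energy estimate.** Let
$$\mathcal E_k^2=\int_{\mathbb R}e^{-2h(\sigma)}\langle H(U)z,z\rangle\,dt,$$
so that $\mathcal E_k$ is comparable to $\|z\|_{L^2}$. Since $HM$ is symmetric,
$$\Big|r\int e^{-2h}\langle HM\partial_tz,z\rangle\,dt\Big|=\frac r2\Big|\int\big\langle\partial_t(e^{-2h}HM)z,z\big\rangle\,dt\Big|\le Cr^{1/2}\mathcal E_k^2.$$
By (5.2) and (5.4), $|\partial_sw|\le Cr$. Also, $y^0$ and $\partial_sy^0=r\partial_tp^0$ are $O(r^{1-})$. Therefore
$$|H(U)-H^0|+|\partial_s(H(U))-\partial_\sigma H^0|\le Cr^{1/2}.$$
The remaining principal terms in $\frac12\frac d{ds}\mathcal E_k^2$ are
$$\int e^{-2h}\Big(\langle H^0Bz,z\rangle+\tfrac12\langle\partial_\sigma H^0z,z\rangle-h'\langle H^0z,z\rangle\Big)dt.$$
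Using (5.1), (5.6) and Lemma 4.5, we obtain
$$\frac12\frac d{ds}\mathcal E_k^2\le\Big(\frac54+C_kr^{1/2}\Big)\mathcal E_k^2+C_{k,\epsilon}\Big(r^{2-\epsilon}+r^{-\epsilon}\sum_{j<k}\mathcal E_j\Big)\mathcal E_k.$$
The function $r^{1/2}$ is integrable in $s$ near $-\infty$. For $\epsilon<\frac38$, Gronwall's inequality and the induction hypothesis give
$$\mathcal E_k(s)\le C_{k,\epsilon}\int_{-\infty}^se^{\frac54(s-s')}e^{(2-2\epsilon)s'}ds'\le C_{k,\epsilon}r^{2-2\epsilon}.$$
This proves (5.5).

In particular, $\|w\|_{H^3}\le Cr^{3/2}$, which improves (5.4) if $r_0$ is small. So $w$ exists on $[r_*,r_0]$, and satisfies (5.5) there for every $k$.

**The limit.** The equation (5.2) bounds the $s$ derivatives of $w$ in terms of its $t$ derivatives. By the Arzelà–Ascoli theorem, a subsequence converges as $r_*\to0$, locally with all derivatives. By (5.5) and Sobolev embedding, the limit solves (4.7) with $U-U^0=O(r^{2-})$.

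Let $f=rq$. The first equation of (4.7) gives $\partial_rf=p$. The first and third give $\partial_s(y-r\partial_tq)=0$. Since $y-r\partial_tq\to0$ as $r\to0$, we have $y=\partial_tf$. Hence $f$ solves (4.6). ∎

### 5.2. Regularity at the origin

**Lemma 5.2.** *The map $u=f(t,r)P(n)$ extends smoothly to $\{t<0,\ |x|\le r_0\}$, and satisfies (1.5).*

*Proof.* Fix a compact interval $I\subset(-\infty,0)$. All bounds in this proof are uniform on $I$, and hold for every $t$ derivative.

The matrix $B_0=D\Phi(0)$ has three distinct real eigenvalues, of which the largest is $1$, with eigenvector $(1,2,0)$. Since $j-B_0$ is invertible for $j\ge2$, (4.7) has a unique formal solution
$$\hat U=\sum_{j\ge1}r^j\hat U_j(t),\qquad\hat U_1=\lambda(t)^{-1}(1,2,0).$$
The substitution $(r,q,p,y)\mapsto(-r,-q,-p,y)$ preserves both (4.7) and $\hat U_1$. By uniqueness, the first component of $\hat U$ contains only odd powers of $r$.

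Let $z$ be the difference between $U$ and the sum of the first $J$ terms of $\hat U$. By Lemma 4.4 and Proposition 5.1, $z=O(r^{3/2})$. Suppose that $z=O(r^\mu)$ for some $\mu>1$. Subtracting the equations gives
$$\partial_sz=B_0z+O(r^{\mu+1})+O(r^{J+1}).$$
Since $\|e^{sB_0}\|\le Ce^s$ for $s\ge0$, we may apply Duhamel's formula from $s=-\infty$. This gives $z=O(r^{\mu+1}+r^{J+1})$, and by iteration, $z=O(r^{J+1})$. Differentiating the equation for $z$ gives the same bound for each $(r\partial_r)^iz$.

As $J$ is arbitrary, $U$ is smooth up to $r=0$, with Taylor series $\hat U$. Thus the Taylor series of $f/r^2=q/r$ is even in $r$, with constant term $\lambda(t)^{-1}$. It follows that $f/r^2$ is a smooth function of $(t,x)$. Finally,
$$u=\frac f{r^2}P(x)=\lambda(t)^{-1}P(x)+O(|x|^4),$$
which gives (1.5). ∎

## 6. Truncation, and decomposition of the solution as in (1.6)

Let $\Gamma\subset\{y=0\}$ be the union of the orbit from Lemma 4.4 and the segment $\{(c,c,0):0\le c\le a\}$. This is a compact set. The following lemma completes the construction.

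**Lemma 6.1.** *For every $\eta>0$, there exist $\tau,r_1>0$ and a smooth solution of (4.6) on $[-\tau,0]\times(0,\infty)$ which equals $f$ for $r\le r_1/2$, vanishes for large $r$, and whose state stays within distance $\eta$ of $\Gamma$.*

*Proof.* By Proposition 5.1 and Lemma 4.5, $\operatorname{dist}(U(t,r),\Gamma)\le Cr^{1/2}$ for all $t$. Also, $|U(0,r)-(a,a,0)|\le Cr^{3/2}$.

Let $r_1\le r_0/2$, and let $\chi$ be a smooth cutoff equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Choose a smooth function $c:\mathbb R\to[0,a]$ with $|c'|\le\eta/4$, such that $c(s)=a$ for $s\le\log(2r_1)$, and $c(s)=0$ for large $s$. At $t=0$, we prescribe
$$\tilde f=\chi\Big(\frac r{r_1}\Big)f+\Big(1-\chi\Big(\frac r{r_1}\Big)\Big)r\,c(\log r),\qquad\partial_t\tilde f=\chi\Big(\frac r{r_1}\Big)\partial_tf.$$
For $r\le2r_1$, the state of these data is within $Cr_1^{3/2}$ of $(a,a,0)$. For $r\ge2r_1$, it is $(c,c+c',0)$. We fix $r_1$ so small that this state, and also $U(t,r)$ for $r\le r_1$, lie within $\eta/2$ of $\Gamma$.

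Since $\alpha>0$, the equation (4.6) is strictly hyperbolic as an evolution in $t$, for $r>0$. Local existence and finite speed of propagation give a smooth solution $\tilde f$ on $[-\tau,0]\times[r_1/2,\infty)$, for some $\tau\in(0,1)$. If $\tau$ is small, then $\tilde f$ vanishes for large $r$, equals $f$ for $r_1/2\le r\le3r_1/4$, and has state within $\eta$ of $\Gamma$. We use $f$ for $r\le3r_1/4$, and $\tilde f$ for $r\ge r_1/2$. ∎

*Proof of Theorems 1.1 and 1.2.* Let $u$ be the equivariant map associated to the solution in Lemma 6.1. By Section 4.2 and Lemma 5.2, it is a smooth solution on $[-\tau,0)\times\mathbb R^d$, and it satisfies (1.5). It is supported in a fixed ball, and is smooth up to $t=0$ away from $x=0$. The estimate (1.6) follows from $U-U^0=O(r^{2-})$.

For (1.2), we have $\Gamma\subset\Delta\times\{0\}$, $\nabla u=F(q,p,n)$ and $\partial_tu=yP(n)$. If $\eta$ is small, then $\operatorname{dist}(\nabla u,\mathcal K)\le\delta/2$, and $\partial_tu$ is bounded. So $\mathcal U$ stays in a compact subset of $\mathcal D$. Together with Section 4.1, this proves Theorem 1.1.

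For (1.3), we take $\eta\le\frac12$. Then $|\partial_tu|=|y|\le\frac12$, and $|\nabla u|^2=p^2+8q^2$ is bounded. This proves Theorem 1.2. ∎
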